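# The quantum capacity of bosonic Gaussian channels with small noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** The thermal attenuator, the thermal amplifier and the additive Gaussian noise channel are the standard models of optical and microwave links. Holevo and Werner computed the rate at which thermal inputs carry quantum information through them. In the presence of thermal noise, the capacity itself has been known only where it vanishes. We prove that the Holevo–Werner rate is exactly the quantum capacity on an explicit set of parameters. This set contains every such channel whose Holevo–Werner rate is at least two qubits per use, and additive noise of variance up to $0.137$. At low enough temperature, it contains every attenuator of transmissivity above $3/4$ and every amplifier. We also determine the capacity under a mean photon number constraint, above an explicit energy.

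The approach is perturbative. Without noise, the optimal input is a product of thermal states. A departure from this input costs a relative entropy at the receiver and gains a relative entropy at the environment. We show that for small noise the gain never exceeds the cost, at any block length, although the channel is not degradable.

## 1 Introduction

A phase-insensitive Gaussian channel multiplies the amplitude of a bosonic mode by $\sqrt\kappa$ and adds isotropic Gaussian noise. Its quantum capacity has been an open problem since the work of Holevo and Werner [1]. We label these channels by two numbers $a,b\ge0$ with $a<1+b$, and put $\kappa=1/(1+b-a)$. The channel $\mathcal N_{a,b}$ acts on Weyl operators by

$$\mathcal N_{a,b}^*(W(\xi))=W(\sqrt\kappa\,\xi)\,e^{-\kappa(a+b)|\xi|^2/2}.\tag{1}$$

Thus $\mathcal N_{0,0}$ is noiseless. Thermal inputs of growing energy achieve the *Holevo–Werner rate*

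$$R(a,b)=-\frac{b\log b-a\log a}{b-a},\qquad R(a,a)=-\log(ea).$$

The usual parameters are as follows. Here $N$ is the mean photon number of the bath, $g(x)=(x+1)\log(x+1)-x\log x$, and logarithms are natural.

| Channel | $\kappa$ | $a$ | $b$ | $R$ |
|---|---|---|---|---|
| Attenuator, transmissivity $\eta$ | $\eta$ | $\frac{1-\eta}{\eta}N$ | $\frac{1-\eta}{\eta}(N+1)$ | $\log\frac{\eta}{1-\eta}-g(N)$ |
| Amplifier, gain $G$ | $G$ | $\frac{G-1}{G}(N+1)$ | $\frac{G-1}{G}N$ | $\log\frac{G}{G-1}-g(N)$ |
| Additive noise, variance $\nu$ | $1$ | $\nu$ | $\nu$ | $-\log(e\nu)$ |

Let $Q(\mathcal N)$ be the quantum capacity, and $Q(\mathcal N,E)$ the capacity with at most $E$ photons per use on average. We prove that for small noise no code improves on the thermal rate.

**Theorem 1.1.** *Let $a,b>0$ and $\nu=\max\{a,b\}$. If*

$$(\sqrt a+\sqrt b)^2(1+6\nu)<1,\tag{2}$$

*then*

$$Q(\mathcal N_{a,b})=R(a,b).$$

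*Condition (2) holds whenever $a+b\le1/4$, and in particular whenever $R(a,b)\ge 2\log2$.*

*Further, let $E>0$ and $K_E=\big(\sqrt a+\sqrt{b(1+1/E)}\big)^2$. If*

$$K_E\Big(1+6\nu+\frac{9\nu^2}{E+1}\Big)\le1,\tag{3}$$

*then*

$$Q(\mathcal N_{a,b},E)=I(E)\equiv g\big(\kappa(E+a)\big)-g(n_1)-g(n_2),\tag{4}$$

*where $n_1,n_2$ are the positive numbers determined by*

$$n_1(n_2+1)=\kappa bE,\qquad (n_1+1)n_2=\kappa a(E+1).\tag{5}$$

*In this case, for every $n$, the product thermal state maximizes the coherent information of $n$ uses among all inputs with mean photon number at most $nE$.*

Condition (2) describes a neighborhood of the noiseless channel. For amplifiers, a reduction to that neighborhood removes the restriction on the gain.

**Theorem 1.2.** *For every $G>1$ and $0<N\le(20G)^{-2}$, the thermal amplifier has quantum capacity $\log\frac{G}{G-1}-g(N)$. Formula (4) holds for all sufficiently large $E$.*

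Mele, Catalano, Fanizza, Giovannetti and Lami [2] recently asked whether Gaussian inputs are exactly optimal for the thermal attenuator at sufficiently small loss. Theorem 1.1 shows that they are, at every temperature. To our knowledge, no positive quantum capacity was previously known exactly for any channel $\mathcal N_{a,b}$ with $a,b>0$.

**Remark 1.3.** We do not determine the capacity at all noise levels. In particular, thermal attenuators with $\eta\le3/4$ are not covered, and we do not claim that (2) is sharp. Some restriction is necessary, since $Q>R$ at points where $R$ vanishes [2, 3].

Our starting point comes from the work of Kanoria and Montanari on the deletion channel [4]. They start from the noiseless channel, whose optimal input is unique. They write the rate of a general input as a baseline, minus a divergence from the noiseless optimum, plus a gain due to the noise. They then show that the divergence controls the gain. For the deletion channel this gives the first terms of a series. For Gaussian channels the optimal input turns out not to move at all, and a similar decomposition gives an exact formula.

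### 1.1 Related work

When $a=0$ or $b=0$, the channel is pure loss or a quantum-limited amplifier. It is then degradable or antidegradable, and its capacity is known [5, 6, 7, 8].

For $a,b>0$, upper bounds have been derived from teleportation simulation [9], from data processing and approximate degradability [10, 11, 12], and from degradable extensions [13, 2, 3]. The degradable extensions leave the following gaps above $R$.

- For the attenuator with fixed $N$ and $\eta=1-\varepsilon$, the gap in [2] is $O(\varepsilon^2\log(1/\varepsilon))$.
- For additive noise, the gap in [13] is $2g\big((\sqrt{1+\nu^2}-1)/2\big)$. Lin [3] reduces it for $\sqrt\nu>0.3639$.

Leditzky, Leung and Smith [14] obtained leading-order results of this type in finite dimension. At larger noise, product thermal inputs are beaten by correlated Gaussian inputs [15, 2] and by non-Gaussian inputs [2, 3].

Watanabe [16] showed that coherent information is additive if the receiver's relative entropy dominates the environment's for all pairs of inputs and all block lengths. This hypothesis fails here (see Section 6), just as it fails for the depolarizing channel [17]. We prove the domination for a single reference state, which is enough.

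Several of our tools have precedents.

- Zhu and Wang [18] compare channels through signed lifts of observables with a variance bound; see also Hirche [19]. The lift in Lemma 4.4 is of this kind, but its variance is controlled at one input only.
- The quadratic form used in that lemma is known to tensorize [20, 21].
- Reverse hypercontractivity was combined with a variational formula for relative entropy to prove converses in [22, 23].
- The harmonic mean inequality in Section 5.4 goes back to Ando [24] and to Lieb and Ruskai [25].
- The filters in Section 5.5 are familiar from Gaussian postselection [26].

### 1.2 Numerical illustration of results

For additive noise, (2) reads $\nu<(\sqrt7-1)/12\approx0.1371$, in units where the vacuum has quadrature variance $1/2$. At $\nu=1/8$, the bounds listed in [3] place the capacity between $1.557$ and $1.631$ qubits per use. Theorem 1.1 shows that it equals $\log_2(8/e)\approx1.557$.

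For the attenuator, put $s=(\sqrt N+\sqrt{N+1})^2$. Then (2) reads

$$\frac{\eta}{1-\eta}>\frac{s+\sqrt{s^2+24s(N+1)}}{2}.$$

| $N$ | $R=0$ at $\eta\approx$ | $Q=R$ for all $\eta\ge$ | $Q$ at the latter value (qubits) |
|---|---|---|---|
| 0.001 | 0.502 | 0.758 | 1.636 |
| 0.01 | 0.514 | 0.773 | 1.687 |
| 0.1 | 0.583 | 0.821 | 1.714 |
| 1 | 0.800 | 0.922 | 1.563 |
| 10 | 0.966 | 0.988 | 1.529 |

The energy required by (3) can be small. For $\eta=0.9$ and $N=0.01$, formula (4) holds for all $E\ge0.3$.

### 1.3 Notation

For $n$ modes with annihilation operators $\hat c$, put $W(\xi)=\exp(\xi\cdot\hat c^\dagger-\bar\xi\cdot\hat c)$ for $\xi\in\mathbb C^n$. The coherent states are $|z\rangle=W(z)|0\rangle$. We write $dz$ for Lebesgue measure on $\mathbb C^n$ divided by $\pi^n$.

The thermal state with mean photon number $x$ is $\tau_x$. It satisfies $\operatorname{tr}\tau_xW(\xi)=e^{-(x+1/2)|\xi|^2}$. We omit the superscript $\otimes n$ on channels and thermal states when $n$ is clear.

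The vector $Z_t\in\mathbb C^n$ has independent centered circular Gaussian coordinates of second moment $t$. We put $P_tf(z)=\mathbb E f(z+Z_t)$.

We write $S$ for von Neumann entropy, $D$ for relative entropy, and $\Phi^*$ for the adjoint of a channel $\Phi$. A *test* is a bounded positive operator with bounded inverse. A *Weyl polynomial* is a finite linear combination of Weyl operators.

### 1.4 Outline of the paper

Section 2 collects known results. Section 3 explains informally where condition (2) comes from. Section 4 states five lemmas and deduces both theorems from them. Section 5 proves the lemmas. Section 6 gives two consequences and some open problems.

## 2 Preliminaries

Let $\mathcal N=\mathcal N_{a,b}$, and let $\Phi$ be a complementary channel. For an $n$-mode state $\rho$ of finite mean photon number, the coherent information is

$$I_c(\rho)=S(\mathcal N(\rho))-S(\Phi(\rho)).$$

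Complementary channels are unique up to isometries. Entropies and relative entropies of their outputs therefore do not depend on the choice of $\Phi$.

**Theorem 2.1** (Wilde and Qi [8]). *We have $Q(\mathcal N,E)=\lim_{n\to\infty}\frac1n\sup I_c(\rho)$, where the supremum is over $n$-mode states of mean photon number at most $nE$.*

The next two lemmas are standard. The second rests on the theorem of Hiai and Petz [27]; see also [28]. Appendix A gives proofs that cover infinite dimension.

**Lemma 2.2.** *If $I_c(\rho)\le nC$ for all $n$ and all $n$-mode states of finite mean photon number, then $Q(\mathcal N)\le C$.*

**Lemma 2.3.** *Let $\omega,\sigma$ be states on a separable Hilbert space, with $\sigma$ faithful.*

*(i) Every test $X$ satisfies $\operatorname{tr}\omega\log X\le D(\omega\|\sigma)+\log\operatorname{tr}\sigma X$.*

*(ii) If $\operatorname{tr}\omega^{\otimes k}\log X\le kC+\log\operatorname{tr}\sigma^{\otimes k}X$ for all $k$ and all tests $X$, then $D(\omega\|\sigma)\le C$.*

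We use the operator monotonicity of the logarithm. We also use the operator Jensen inequalities [29]: for a unital positive map $\Psi$ and a test $X$,

$$\Psi(\log X)\le\log\Psi(X),\qquad \Psi(X)^2\le\Psi(X^2).\tag{6}$$

**Theorem 2.4** (Borell's reverse hypercontractivity [30]). *Let $Y,Y'$ be independent standard Gaussian vectors in any dimension, and let $\varphi$ be a positive measurable function. Put $U_r\varphi(y)=\mathbb E\varphi(ry+\sqrt{1-r^2}\,Y')$ and $\|\varphi\|_p=(\mathbb E\varphi(Y)^p)^{1/p}$. If $q<p<1$ are nonzero and $0\le r\le\sqrt{(1-p)/(1-q)}$, then $\|U_r\varphi\|_q\ge\|\varphi\|_p$.*

Write $\mathcal T_\nu=\mathcal N_{\nu,\nu}$ for the additive noise channel, so that $\mathcal T_\nu(\rho)=\mathbb E\,W(Z_\nu)\rho W(Z_\nu)^\dagger$. Equation (1) gives the composition rule

$$\mathcal N_{a',b'}\circ\mathcal N_{a,b}=\mathcal N_{a+a'/\kappa,\;b+b'/\kappa}.\tag{7}$$

Take $\nu=\max\{a,b\}$, $a'=\kappa(\nu-a)$ and $b'=\kappa(\nu-b)$. This pair is admissible, since $1+b'-a'=\kappa>0$. Hence $\mathcal T_\nu$ is obtained by processing the output of $\mathcal N$, and

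$$D(\mathcal T_\nu(\rho)\|\mathcal T_\nu(\tau_E))\le D(\mathcal N(\rho)\|\mathcal N(\tau_E)).\tag{8}$$

Finally, for a bounded function $f$ on $\mathbb C^n$, let

$$\mathcal A(f)=\int f(z)\,|z\rangle\langle z|\,dz$$

be its anti-Wick operator. The map $\mathcal A$ is unital and completely positive. With $e_\zeta(z)=\exp(\zeta\cdot\bar z-\bar\zeta\cdot z)$, it satisfies

$$\begin{gathered}\mathcal A(P_te_\zeta)=e^{-(t+1/2)|\zeta|^2}W(\zeta),\qquad W(w)^\dagger\mathcal A(f)W(w)=\mathcal A(f(\cdot+w)),\\ \operatorname{tr}\tau_x\mathcal A(f)=\mathbb Ef(Z_{x+1}).\end{gathered}\tag{9}$$

## 3 Intuition behind the main theorem

This section is informal, and the proofs do not depend on it. Consider additive noise of variance $\nu$.

At $\nu=0$ the coherent information is $S(\rho)$. Its unique maximizer at $E$ photons per mode is $\tau_E^{\otimes n}$. For $\nu>0$ and any input of that energy, expanding around this maximizer gives

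$$I_c(\rho)=nI(E)-D(\mathcal N(\rho)\|\mathcal N(\tau_E))+D(\Phi(\rho)\|\Phi(\tau_E)).$$

So an input beats the thermal state only if the environment can tell it from the thermal state better than the receiver can.

For small $\nu$ this seems unlikely. The receiver sees the input blurred by noise of variance $\nu$. The environment interacts only weakly with the input, and at high energy it sees a blur of variance about $1/(8\nu)$. The difficulty is to use this for inputs that are entangled over arbitrarily many modes. No channel maps the receiver's output to the environment's, so data processing does not apply.

We therefore convert tests instead of states. Take a test $\Omega$ on the environment and pull it back to the input. It becomes a very smooth operator, blurred by variance $1/(8\nu)$. We spend this smoothness in two portions.

1. Variance $1/2$ lets us write the operator as $\mathcal A$ applied to an ordinary function. The function may take negative values, but we can replace it by its absolute value without changing its $L^2$ norm.
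2. Variance $3\nu$ lets us move the receiver's noise outside a logarithm. This produces a test for the receiver that is at least as good as $\Omega$.

The second step runs against Jensen's inequality. It is possible because a smooth enough positive function is bounded by a local harmonic mean of another function with the same $L^2$ norm, and harmonic means pass through $\mathcal A$ in the right direction. Neither step loses a constant per mode. The requirement is

$$\frac1{8\nu}>\frac12+3\nu,$$

which is (2) with $a=b=\nu$.

## 4 Proof of the main theorem: Outline

From now on $a,b,E>0$. The first lemma describes the environment.

**Lemma 4.1.** *There are a complementary channel $\Phi$ of $\mathcal N_{a,b}$ with two output modes, and real numbers $v_1,v_2$, with the following properties.*

*(i) The state $\sigma\equiv\Phi(\tau_E)$ equals $\tau_{n_1}\otimes\tau_{n_2}$, with $n_1,n_2$ as in (5).*

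*(ii) The operator $\Phi^*(W(\xi_1,\xi_2))$ is a scalar multiple of $W(v_1\xi_1-v_2\bar\xi_2)$. An input with mean photon number $E_0$ gives mean photon number $n_j+v_j^2(E_0-E)$ in output mode $j$.*

*(iii) The number $F\equiv\sum_jv_j^2/\sqrt{n_j(n_j+1)}$ satisfies $F^{-2}=(E+1)(E+1/K_E)$. Consequently, (3) is equivalent to $(E+1+3\nu)F\le1$.*

**Definition 4.2.** The pair $(\mathcal N,E)$ has the *comparison property* if, for every $n$ and every $n$-mode state $\rho$,

$$D(\Phi(\rho)\|\Phi(\tau_E))\le D(\mathcal N(\rho)\|\mathcal N(\tau_E)).$$

**Lemma 4.3.** *If $(\mathcal N,E)$ has the comparison property, then every $n$-mode state with mean photon number at most $nE$ satisfies $I_c(\rho)\le I_c(\tau_E^{\otimes n})=nI(E)$. Hence $Q(\mathcal N,E)=I(E)$. If the property holds for all large $E$, then $Q(\mathcal N)=R(a,b)$.*

The next two lemmas carry out the two steps of Section 3.

**Lemma 4.4.** *Let $t\ge0$ satisfy $(E+1+t)F\le1$. For every self-adjoint Weyl polynomial $\Omega$ on the $2n$ modes of the environment, there is a bounded continuous $h:\mathbb C^n\to\mathbb R$ with*

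$$\Phi^*(\Omega)=\mathcal A(P_th),\qquad \mathbb E\,h(Z_{E+1+t})^2\le\operatorname{tr}\sigma\Omega^2.$$

**Lemma 4.5.** *Let $\nu>0$, and let $h$ be a continuous function on $\mathbb C^n$ lying between two positive constants. For every $n$-mode state $\rho$,*

$$2\operatorname{tr}\rho\log\mathcal A(P_{3\nu}h)\le D(\mathcal T_\nu(\rho)\|\mathcal T_\nu(\tau_E))+\log\mathbb E\,h(Z_{E+1+3\nu})^2.$$

The last lemma is the reduction needed for Theorem 1.2.

**Lemma 4.6.** *Let $\delta>0$ and $u=\delta+b$. Put*

$$\tilde a=\frac{au}{1+u-a},\qquad \tilde b=\frac{b(1+u)}{\delta},\qquad \tilde E=\frac{uE}{u+E+1}.$$

*Then $0<\tilde a<1+\tilde b$. If $(\mathcal N_{\tilde a,\tilde b},\tilde E)$ has the comparison property, so does $(\mathcal N_{a,b},E)$.*

**Proof of Theorem 1.1.** *Step 1: condition (3) implies the comparison property.* Fix $n$ and $\rho$, and put $C=D(\mathcal N(\rho)\|\mathcal N(\tau_E))$. We may assume $C<\infty$.

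Let $\Omega$ be a test on the environment that is also a Weyl polynomial. By Lemma 4.1(iii), Lemma 4.4 applies with $t=3\nu$ and gives a function $h$. For $\epsilon>0$ put $h_\epsilon=\sqrt{h^2+\epsilon}$. Since $h\le h_\epsilon$, we have $\Phi^*(\Omega)\le\mathcal A(P_{3\nu}h_\epsilon)$. Therefore

$$\begin{aligned}
\operatorname{tr}\Phi(\rho)\log\Omega^2
&\le2\operatorname{tr}\rho\log\Phi^*(\Omega)\\
&\le2\operatorname{tr}\rho\log\mathcal A(P_{3\nu}h_\epsilon)\\
&\le C+\log(\operatorname{tr}\sigma\Omega^2+\epsilon).
\end{aligned}$$

The first line is (6), and the second is operator monotonicity. The third combines Lemma 4.5, inequality (8) and the norm bound of Lemma 4.4. Letting $\epsilon\to0$ gives

$$\operatorname{tr}\Phi(\rho)\log\Omega^2\le C+\log\operatorname{tr}\sigma\Omega^2.\tag{10}$$

The Weyl polynomials form a unital $*$-algebra that is strongly dense in the bounded operators. By Kaplansky's density theorem, any $\Omega$ with $0<c_1\le\Omega\le c_2$ is a strong limit of self-adjoint Weyl polynomials obeying the same bounds. Both sides of (10) are strongly continuous on this set. So (10) holds for every test $\Omega$.

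Every test is the square of a test. Apply (10) to the $nk$-mode state $\rho^{\otimes k}$, for which $C$ becomes $kC$. Lemma 2.3(ii) then gives $D(\Phi(\rho)\|\sigma)\le C$.

*Step 2: the capacities.* Under (3), Lemma 4.3 gives (4) and the optimality of $\tau_E^{\otimes n}$. As $E\to\infty$, the left side of (3) tends to the left side of (2). So (2) implies (3) for all large $E$, and Lemma 4.3 gives $Q=R$.

*Step 3: the sufficient conditions.* Put $x=a+b$ and $y=(\sqrt a+\sqrt b)^2$, so that $(\sqrt a-\sqrt b)^2=2x-y$. The arithmetic-geometric mean inequality gives

$$3|a-b|\le\tfrac12\big(y+9(2x-y)\big)=9x-4y.$$

Since $6\nu=3x+3|a-b|$, for $x\le1/4$ we obtain

$$y(1+6\nu)\le y(1+12x-4y)\le4y(1-y)\le1.$$

The last inequality is strict unless $y=1/2$. That case forces $a=b=1/8$, where $y(1+6\nu)=7/8$. So (2) holds.

Finally, $-1-R(a,b)$ is the average of $\log$ over the interval with endpoints $a$ and $b$. By concavity, this is at least the average over the concentric interval $[0,x]$, which is $\log x-1$. Hence $R\le-\log x$, and $R\ge2\log2$ implies $x\le1/4$. ∎

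**Proof of Theorem 1.2.** Here $b=N(G-1)/G\le1/(400G^2)$ and $a=1-1/G+b<1$. Apply Lemma 4.6 with $\delta=1/(8G)$. Then $u\le0.1275/G$ and $1+u-a=9/(8G)$. Hence $\tilde a\le0.114$ and $\tilde b\le0.023$.

The function $(1+u)^2/u$ decreases on $(0,1)$, and $u\ge\delta$. Thus

$$\tilde b\Big(1+\frac1u\Big)=\frac{b(1+u)^2}{u\delta}\le b\Big(1+\frac1\delta\Big)^2=\frac{N(G-1)(8G+1)^2}{G}\le64G^2N\le0.16.$$

The second factor in (3) is at most $(1+3\nu)^2$. So the left side of (3), evaluated at $(\tilde a,\tilde b)$ and energy $u$, is at most

$$\big(\sqrt{0.114}+0.4\big)^2(1.342)^2<0.99.$$

Since $\tilde E\to u$ as $E\to\infty$, condition (3) holds for $(\tilde a,\tilde b,\tilde E)$ for all large $E$. Step 1 above gives the comparison property for $(\mathcal N_{\tilde a,\tilde b},\tilde E)$. Lemmas 4.6 and 4.3 complete the proof. ∎

## 5 Proofs of the Lemmas

Sections 5.1 and 5.2 describe the environment and the rate of a general input. Sections 5.3 and 5.4 contain the core of the argument. Section 5.5 proves the reduction.

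### 5.1 Characterization of the environment

**Proof of Lemma 4.1.** By (7), $\mathcal N$ is pure loss of transmissivity $\lambda=1/(1+b)$ followed by a quantum-limited amplifier of gain $\gamma=\kappa(1+b)=1+\kappa a$. Dilate the two stages with vacuum modes $\hat f_1,\hat f_2$. The mode between the stages is $\hat m=\sqrt\lambda\,\hat c+\sqrt{1-\lambda}\,\hat f_1$. The two modes of the environment are given by

$$\hat e_1=\sqrt{1-\lambda}\,\hat c-\sqrt\lambda\,\hat f_1,\qquad \hat e_2^\dagger=\sqrt{\kappa a}\,\hat m+\sqrt\gamma\,\hat f_2^\dagger.$$

So the column $\hat x=(\hat e_1,\hat e_2^\dagger)^T$ equals $w_0\hat c+w_1\hat f_1+w_2\hat f_2^\dagger$, where

$$w_0=\begin{pmatrix}\sqrt{1-\lambda}\\ \sqrt{\kappa a\lambda}\end{pmatrix},\qquad w_1=\begin{pmatrix}-\sqrt\lambda\\ \sqrt{\kappa a(1-\lambda)}\end{pmatrix},\qquad w_2=\begin{pmatrix}0\\ \sqrt\gamma\end{pmatrix}.$$

These vectors satisfy

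$$\det(w_0,w_1)^2=\kappa a,\qquad\det(w_0,w_2)^2=\kappa b,\qquad\det(w_1,w_2)^2=\kappa.\tag{11}$$

For the input $\tau_E$, the environment is in a centered Gaussian state with $\langle\hat x_j\hat x_k\rangle=0$. The matrices $\langle\hat x_j^\dagger\hat x_k\rangle$ and $\langle\hat x_k\hat x_j^\dagger\rangle$ are, respectively,

$$A=Ew_0w_0^T+w_2w_2^T,\qquad B=(E+1)w_0w_0^T+w_1w_1^T.$$

Both are positive definite, and $B-A=J\equiv\operatorname{diag}(1,-1)$.

Choose a real invertible $T$ such that $TAT^T$ and $TBT^T$ are diagonal. Then $TJT^T$ is diagonal with one entry of each sign. After rescaling and possibly exchanging the rows of $T$, we have $TJT^T=J$. Hence $(\hat d_1,\hat d_2^\dagger)^T=T\hat x$ defines canonical modes, related to $\hat e_1,\hat e_2$ by a Gaussian unitary. Take these as the output modes of $\Phi$, and put $(v_1,v_2)^T=Tw_0$.

In these modes the state is a product $\tau_{n_1}\otimes\tau_{n_2}$, where

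$$TAT^T=\operatorname{diag}(n_1,n_2+1),\qquad TBT^T=\operatorname{diag}(n_1+1,n_2).$$

Since $|\det T|=1$, taking determinants gives (5). The positive solution of (5) is unique, because the equations fix $n_1-n_2$ and their left sides are increasing. This proves (i). Part (ii) follows from $\hat d_1=v_1\hat c+\cdots$ and $\hat d_2=v_2\hat c^\dagger+\cdots$, where the omitted terms involve only the independent vacuum modes.

For (iii), let $A_j,B_j$ be the diagonal entries just displayed, and let $r_j=A_j/B_j$. The $r_j$ are the roots of $\det(A-rB)$. By (11) and the Cauchy–Binet formula,

$$\det(A-rB)=\kappa\big[(E-r(E+1))(b-ra)-r\big].$$

Reading off the sum and product of the roots gives

$$r_1r_2=\frac{bE}{a(E+1)},\qquad(\sqrt{r_1}+\sqrt{r_2})^2=\frac{EK_E+1}{a(E+1)}.$$

Also,

$$\sum_j\frac{v_j^2}{A_j}=w_0^TA^{-1}w_0=\frac1E,\qquad\sum_j\frac{v_j^2}{A_j}r_j=w_0^TB^{-1}w_0=\frac1{E+1}.$$

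Since $\sqrt{r_j}=(r_j+\sqrt{r_1r_2})/(\sqrt{r_1}+\sqrt{r_2})$, we conclude that

$$F=\sum_j\frac{v_j^2}{A_j}\sqrt{r_j}=\frac{\frac1{E+1}+\frac{\sqrt{r_1r_2}}E}{\sqrt{r_1}+\sqrt{r_2}}=\frac{\sqrt{K_E}}{(E+1)\sqrt a}\sqrt{\frac{a(E+1)}{EK_E+1}}.$$

This is the stated formula. Expanding the inequality $(E+1+3\nu)^2\le(E+1)(E+1/K_E)$ shows that it is equivalent to (3). ∎

### 5.2 Rate achieved by an input

**Proof of Lemma 4.3.** Put $\beta(x)=\log(1+1/x)$, so that

$$-\log\tau_x=g(x)+\beta(x)(\hat c^\dagger\hat c-x).$$

For a finite-energy state $\omega$ and a product $\omega_0$ of faithful thermal states, $S(\omega)=-\operatorname{tr}\omega\log\omega_0-D(\omega\|\omega_0)$.

Let $\rho$ have mean photon number $nE_\rho$, and apply this identity to both outputs. The receiver's mean photon number is $n\kappa(E_\rho+a)$, and $\mathcal N(\tau_E)=\tau_{\kappa(E+a)}$. The environment is described by Lemma 4.1. We obtain

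$$I_c(\rho)=nI(E)+n\mu(E_\rho-E)-D(\mathcal N(\rho)\|\mathcal N(\tau_E))+D(\Phi(\rho)\|\sigma),\tag{12}$$

where $\mu=\kappa\beta(\kappa(E+a))-\sum_jv_j^2\beta(n_j)$.

To find the sign of $\mu$, take $n=1$ and $\rho=W(z)\tau_EW(z)^\dagger$ with $z\neq0$. Both outputs are then displaced, so $I_c(\rho)=I(E)$, while $E_\rho=E+|z|^2$. The comparison property and (12) give $\mu|z|^2\ge0$.

For a general $\rho$ with $E_\rho\le E$, equation (12) now gives $I_c(\rho)\le nI(E)$, with equality at $\tau_E^{\otimes n}$. By Theorem 2.1, $Q(\mathcal N,E)=I(E)$.

Next we check that $I(E)\to R(a,b)$ as $E\to\infty$. From (5), $n_1-n_2=\kappa((b-a)E-a)$. Also $g(x)=\log(ex)+o(1)$ for large $x$.

- If $b>a$, then $n_1\sim\kappa(b-a)E$ and $n_2\to a/(b-a)$. So $I(E)\to-\log(b-a)-g(a/(b-a))=R(a,b)$.
- If $a>b$, the same argument applies with the roles of $(a,n_2)$ and $(b,n_1)$ exchanged.
- If $a=b$, then $n_1\sim n_2\sim\sqrt{aE}$. So $I(E)\to-\log(ea)$.

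Suppose the comparison property holds for all large $E$. Then $Q(\mathcal N)\ge\lim_EQ(\mathcal N,E)=R$. Conversely, a fixed finite-energy state satisfies $I_c(\rho)\le nI(E)$ for all large $E$, and hence $I_c(\rho)\le nR$. Lemma 2.2 gives $Q(\mathcal N)\le R$. ∎

### 5.3 From the environment's tests to functions

**Proof of Lemma 4.4.** Put $V=E+1+t$. For $\xi=(\xi_1,\xi_2)\in\mathbb C^n\times\mathbb C^n$, define a real-linear map and a real inner product by

$$L\xi=v_1\xi_1-v_2\bar\xi_2,\qquad\langle\xi,\xi'\rangle_\sigma=\sum_{j=1}^2\sqrt{n_j(n_j+1)}\,\operatorname{Re}(\bar\xi_j\cdot\xi'_j).$$

The Cauchy–Schwarz inequality and the hypothesis give

$$V|L\xi|^2\le VF\langle\xi,\xi\rangle_\sigma\le\langle\xi,\xi\rangle_\sigma.\tag{13}$$

Normalize the Weyl operators and the characters by

$$\widehat W(\xi)=\frac{W(\xi)}{\operatorname{tr}\sigma W(\xi)},\qquad\phi_\zeta=e^{V|\zeta|^2}e_\zeta.$$

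By Lemma 4.1(ii), $\Phi^*(\widehat W(\xi))$ is a multiple of $W(L\xi)$. Its expectation in $\tau_E$ is one, which fixes the multiple. With (9), this gives

$$\Phi^*(\widehat W(\xi))=e^{(E+1/2)|L\xi|^2}W(L\xi)=\mathcal A(P_t\phi_{L\xi}).\tag{14}$$

We need two Gram kernels:

$$\begin{aligned}
\mathbb E\big[\overline{\phi_\zeta(Z_V)}\,\phi_{\zeta'}(Z_V)\big]&=e^{2V\operatorname{Re}(\bar\zeta\cdot\zeta')},\\
\operatorname{tr}\big[\sigma^{1/2}\widehat W(\xi)^\dagger\sigma^{1/2}\widehat W(\xi')\big]&=e^{2\langle\xi,\xi'\rangle_\sigma}.
\end{aligned}\tag{15}$$

The first follows from $\mathbb E\,e_\zeta(Z_V)=e^{-V|\zeta|^2}$. The second factorizes over modes. For one mode, $\operatorname{tr}[\tau_x^{1/2}W(\xi)^\dagger\tau_x^{1/2}W(\xi')]$ is the expectation of $W(\xi')\otimes W(\bar\xi)$ in the two-mode squeezed vacuum that purifies $\tau_x$. This expectation is

$$\exp\Big(-(x+\tfrac12)(|\xi|^2+|\xi'|^2)+2\sqrt{x(x+1)}\operatorname{Re}(\bar\xi\xi')\Big),$$

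and the normalization removes the first term of the exponent.

Write $\Omega=\sum_kc_k\widehat W(\xi^{(k)})$, a finite sum, and put $h_0=\sum_kc_k\phi_{L\xi^{(k)}}$. By (14), $\Phi^*(\Omega)=\mathcal A(P_th_0)$. Define real symmetric matrices by

$$X_{kl}=2V\operatorname{Re}\big(\overline{L\xi^{(k)}}\cdot L\xi^{(l)}\big),\qquad Y_{kl}=2\langle\xi^{(k)},\xi^{(l)}\rangle_\sigma-X_{kl}.$$

The matrix $X$ is a Gram matrix. By (13), so is $Y$. The Schur product theorem then shows that the matrix with entries

$$e^{X_{kl}+Y_{kl}}-e^{X_{kl}}=\sum_{i\ge0,\;j\ge1}\frac{X_{kl}^iY_{kl}^j}{i!\,j!}$$

is positive semidefinite. Evaluating its quadratic form at $(c_k)$ and using (15), we obtain

$$\mathbb E|h_0(Z_V)|^2\le\operatorname{tr}\big[\sigma^{1/2}\Omega\sigma^{1/2}\Omega\big]\le\operatorname{tr}\sigma\Omega^2.$$

The last step is the Cauchy–Schwarz inequality for the Hilbert–Schmidt inner product.

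Since $\Phi^*(\Omega)$ is self-adjoint, $h=\operatorname{Re}h_0$ also satisfies $\Phi^*(\Omega)=\mathcal A(P_th)$. It is a trigonometric polynomial, hence bounded and continuous, and $|h|\le|h_0|$. ∎

### 5.4 From functions to the receiver's tests

**Proof of Lemma 4.5.** Define

$$f=\big(P_{2\nu}(h^2)\big)^{1/2},\qquad f_0=\frac1{P_\nu(1/f)}.$$

Both functions lie between the same positive constants as $h$. In particular, $\mathcal A(f)$ and $\mathcal A(f_0)$ are tests.

*Step 1: a pointwise bound.* Fix $z$, and identify $\mathbb C^n$ with $\mathbb R^{2n}$ so that $Z_1$ is a standard Gaussian vector. Apply Theorem 2.4 to $\varphi(y)=h(z+\sqrt{3\nu}\,y)^2$ with $p=1/2$, $q=-1/2$ and $r=1/\sqrt3$. Here $U_r\varphi(y)=f(z+\sqrt\nu\,y)^2$. So

$$\|U_r\varphi\|_{-1/2}=f_0(z)^2,\qquad\|\varphi\|_{1/2}=\big(P_{3\nu}h(z)\big)^2.$$

We conclude that

$$P_{3\nu}h\le f_0.\tag{16}$$

*Step 2: harmonic means pass through $\mathcal A$.* Let $f^w=f(\cdot+w)$. At each point $z$, the matrix

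$$\begin{pmatrix}f^w&f_0\\ f_0&f_0^2/f^w\end{pmatrix}$$

is positive semidefinite. Tensor it with $|z\rangle\langle z|$, integrate over $z$, and take the Schur complement. This gives

$$\mathcal A(f_0)\,\mathcal A(f^w)^{-1}\mathcal A(f_0)\le\mathcal A(f_0^2/f^w).$$

By (9), $\mathcal A(f^w)^{-1}=W(w)^\dagger\mathcal A(f)^{-1}W(w)$. Average over $w=Z_\nu$. The right side becomes $\mathcal A(f_0^2P_\nu(1/f))=\mathcal A(f_0)$. Multiplying on both sides by $\mathcal A(f_0)^{-1}$ gives

$$\mathcal T_\nu^*\big(\mathcal A(f)^{-1}\big)\le\mathcal A(f_0)^{-1}.\tag{17}$$

Now use (16), then (17), then (6) with $X=\mathcal A(f)^{-1}$:

$$\log\mathcal A(P_{3\nu}h)\le\log\mathcal A(f_0)\le-\log\mathcal T_\nu^*\big(\mathcal A(f)^{-1}\big)\le\mathcal T_\nu^*\big(\log\mathcal A(f)\big).\tag{18}$$

*Step 3: the receiver's test.* By (18), and Lemma 2.3(i) with the test $\mathcal A(f)^2$,

$$\begin{aligned}
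2\operatorname{tr}\rho\log\mathcal A(P_{3\nu}h)&\le\operatorname{tr}\mathcal T_\nu(\rho)\log\big(\mathcal A(f)^2\big)\\
&\le D(\mathcal T_\nu(\rho)\|\mathcal T_\nu(\tau_E))+\log\operatorname{tr}\mathcal T_\nu(\tau_E)\mathcal A(f)^2.
\end{aligned}$$

Finally, $\mathcal T_\nu(\tau_E)=\tau_{E+\nu}$. By (6) and (9),

$$\operatorname{tr}\tau_{E+\nu}\mathcal A(f)^2\le\operatorname{tr}\tau_{E+\nu}\mathcal A(f^2)=\mathbb E\,P_{2\nu}(h^2)(Z_{E+1+\nu})=\mathbb E\,h(Z_{E+1+3\nu})^2.\qquad∎$$

### 5.5 A modified channel

Let the receiver make a coarse measurement of position in phase space and reveal the outcome to the environment. Given the outcome, the two parties face a new Gaussian channel.

**Proof of Lemma 4.6.** We have $1+u-a=\delta+1/\kappa>0$. Direct substitution gives

$$1+\tilde b=\frac{u(1+b)}\delta,\qquad\frac1{\tilde\kappa}\equiv1+\tilde b-\tilde a=\frac{u(1+u)}{\kappa\delta(1+u-a)}>0.$$

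So $\tilde{\mathcal N}=\mathcal N_{\tilde a,\tilde b}$ is a channel.

*Step 1: a filtering identity.* We claim that every trace-class operator $X$ on one mode satisfies

$$\kappa\,\tau_{\kappa\delta}^{1/2}\,\mathcal N(X)\,\tau_{\kappa\delta}^{1/2}=\tilde{\mathcal N}\big(\tau_u^{1/2}X\tau_u^{1/2}\big).\tag{19}$$

Use the unnormalized coherent vectors $|z)=e^{|z|^2/2}|z\rangle$. With $q_x=x/(1+x)$, they satisfy $\tau_x^{1/2}|z)=(1+x)^{-1/2}|\sqrt{q_x}\,z)$. The state $\mathcal N(|z\rangle\langle z|)$ is $\tau_{\kappa a}$ displaced by $\sqrt\kappa z$. Hence

$$(y|\,\mathcal N\big(|z)(z|\big)\,|y)=\frac1{\kappa(1+b)}\exp\frac{a|y|^2+b|z|^2+2\kappa^{-1/2}\operatorname{Re}(\bar yz)}{1+b}.$$

A bounded linear map on trace-class operators is determined by this kernel. So (19) amounts to four identities, three for the exponent and one for the prefactor:

$$\frac{q_{\kappa\delta}\,a}{1+b}=\frac{\tilde a}{1+\tilde b},\qquad\frac b{1+b}=\frac{q_u\tilde b}{1+\tilde b},\qquad\frac{q_{\kappa\delta}}{\kappa(1+b)^2}=\frac{q_u}{\tilde\kappa(1+\tilde b)^2},$$

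$$(1+\kappa\delta)(1+b)=(1+u)\,\tilde\kappa\,(1+\tilde b).$$

Each follows from the formulas for $1+\tilde b$ and $\tilde\kappa$ above, together with $1+\kappa\delta=\kappa(1+u-a)$.

*Step 2: the measurement.* On $n$ modes, define

$$M_z=\kappa^{n/2}\tau_{\kappa\delta}^{1/2}W(\sqrt\kappa z)^\dagger,\qquad L_z=\tau_u^{1/2}W(z)^\dagger.$$

Then $\int M_z^\dagger M_z\,dz$ is the identity, so $(M_z)$ is an instrument on the receiver's system. By (19) and the displacement covariance of $\mathcal N$,

$$M_z\,\mathcal N(X)\,M_z^\dagger=\tilde{\mathcal N}(L_zXL_z^\dagger).\tag{20}$$

Let $U$ be the Stinespring isometry of $\mathcal N^{\otimes n}$ associated with $\Phi$. Taking traces in (20) shows that $\|(M_z\otimes1)U\psi\|=\|L_z\psi\|$ for every vector $\psi$. Since $L_z$ has dense range, there is an isometry $U_z$ with

$$U_zL_z=(M_z\otimes1)U.$$

By (20) and density, $U_z$ is a Stinespring isometry of $\tilde{\mathcal N}^{\otimes n}$. Let $\Phi_z$ be the corresponding complementary channel.

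For the input $\rho$, the outcome has density $p(z)=\operatorname{tr}L_z\rho L_z^\dagger>0$. Put $\rho_z=L_z\rho L_z^\dagger/p(z)$. Given $z$, the receiver holds $\tilde{\mathcal N}(\rho_z)$ and the environment holds $\Phi_z(\rho_z)$. Let $p_0(z)$ and $\omega_z$ be the corresponding density and state for the input $\tau_E^{\otimes n}$.

*Step 3: the comparison.* The kernel $(y|\cdot|y)$ of a displaced copy of $\tau_E^{\otimes n}$ is $\exp(q_E|y|^2+\text{affine terms})$. Conjugation by $\tau_u^{1/2}$ replaces $q_E$ by $q_uq_E=q_{\tilde E}$. So $\omega_z$ is a displaced copy of $\tau_{\tilde E}^{\otimes n}$.

Displacing both inputs changes neither output relative entropy. The comparison property of $(\tilde{\mathcal N},\tilde E)$ therefore applies with the reference state $\omega_z$. Hence

$$\begin{aligned}
D(\Phi(\rho)\|\Phi(\tau_E))
&\le D(p\|p_0)+\int p(z)\,D(\Phi_z(\rho_z)\|\Phi_z(\omega_z))\,dz\\
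&\le D(p\|p_0)+\int p(z)\,D(\tilde{\mathcal N}(\rho_z)\|\tilde{\mathcal N}(\omega_z))\,dz\\
&\le D(\mathcal N(\rho)\|\mathcal N(\tau_E)).
\end{aligned}$$

The right sides of the first two lines are relative entropies of classical-quantum states. The first inequality is monotonicity under discarding $z$, and the last is monotonicity under the instrument. See [31] for these facts with continuous outcomes. ∎

## 6 Discussion

The known exact capacities of Gaussian channels rest on degradability, which also forces the private and quantum capacities to agree. The channels solved here behave differently.

**Proposition 6.1.** *Let $a,b>0$ and suppose (3) holds. Then some single-mode ensemble with mean photon number $E$ has private information strictly larger than $Q(\mathcal N_{a,b},E)$.*

*Proof.* The private information of an ensemble is the receiver's Holevo information minus the environment's. Take the states $\tau_\epsilon$ displaced by $Z_{E-\epsilon}$. Their average is $\tau_E$, so the private information is $I(E)-I(\epsilon)$.

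At energy $\epsilon\to0$, equations (5) give $n_2=\kappa a+O(\epsilon)$ and $n_1=\epsilon b/(1+b)+O(\epsilon^2)$. Hence

$$I(\epsilon)=-\frac b{1+b}\,\epsilon\log\frac1\epsilon+O(\epsilon),$$

which is negative for small $\epsilon$. Theorem 1.1 gives $I(E)=Q(\mathcal N_{a,b},E)$, and the claim follows. ∎

These are the ensembles that Sharma, Wilde, Adhikari and Takeoka [11] used to bound the private capacity from below. The new point is that their rate exceeds the quantum capacity itself.

The same computation shows that the comparison property fails at very small energy, because the vacuum has $I_c=0>I(\epsilon)$. So the receiver does not dominate the environment for all pairs of inputs, and some lower bound on $E$ is needed in Theorem 1.1.

**Remark 6.2.** The proof of Theorem 1.1 allows the channel to vary from mode to mode. Inequality (13) and identity (12) are sums over modes. In Lemma 4.5, each coordinate can be scaled by its own $\sqrt{3\nu}$ while $r=1/\sqrt3$ stays fixed. So the unconstrained quantum capacity of a finite tensor product of channels satisfying (2) is the sum of their Holevo–Werner rates.

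Theorem 1.2 shows that the capacity formula of every quantum-limited amplifier extends to small positive temperature. We expect the same for every pure-loss channel of positive capacity.

**Conjecture 6.3.** *For every $\eta\in(1/2,1)$ there is $N_0(\eta)>0$ such that the thermal attenuator has capacity $\log\frac\eta{1-\eta}-g(N)$ for all $N\le N_0(\eta)$.*

Theorem 1.1 proves this for $\eta>3/4$. The following questions also remain.

- At what noise level does the Holevo–Werner rate stop being optimal? For additive noise, the answer lies between $0.137$ and $1/e$, by Theorem 1.1 and [2, 3].
- Which inputs are optimal at energies too small for (3)?
- Does a strong converse hold at the rate $R(a,b)$ under (2)?
- What is the private capacity in this regime?

## Appendix A. Proofs of preliminary results

**Proof of Lemma 2.2.** Consider codes of dimension $M_n$ whose error tends to zero. Encode half of a maximally entangled state whose other half is a system $A'$. This gives a state of $A'$ and the $n$ input modes from which the decoder recovers the maximally entangled state with fidelity tending to one.

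This fidelity is linear in the state, so we may take the state to be pure. Truncate it at a large finite photon number and normalize. With a high enough cutoff, the decoded state is within trace distance $\epsilon_n\to0$ of the target.

Let $\rho_n$ be the input marginal of the truncated state. Data processing and the Alicki–Fannes–Winter inequality [32] give

$$(1-2\epsilon_n)\log M_n-g(\epsilon_n)\le I_c(\rho_n)\le nC.$$

Divide by $n$ and let $n\to\infty$. ∎

**Proof of Lemma 2.3.** For probability measures, the Donsker–Varadhan formula states that

$$D(p\|q)=\sup_f\big[\mathbb E_p\log f-\log\mathbb E_qf\big],$$

where $f$ ranges over functions lying between two positive constants.

For (i), measure $X$, take $f$ to be the measured value, and use monotonicity of relative entropy.

For (ii), let $\{\Lambda_y\}$ be a finite measurement on $k$ copies, and let $f>0$. Put $X=\sum_yf(y)\Lambda_y$. By (6),

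$$\sum_y\operatorname{tr}(\omega^{\otimes k}\Lambda_y)\log f(y)\le\operatorname{tr}\omega^{\otimes k}\log X.$$

So the hypothesis bounds the relative entropy of the two outcome distributions by $kC$.

Let $\Pi_m$ be finite-rank projections increasing to the identity. Define channels with finite-dimensional output by

$$\Gamma_m(\omega)=\Pi_m\omega\Pi_m\oplus\operatorname{tr}[(1-\Pi_m)\omega].$$

The Hiai–Petz theorem [27] states that, in finite dimension, relative entropy is the limit of $1/k$ times the largest measured relative entropy on $k$ copies. A measurement that follows $\Gamma_m^{\otimes k}$ is a measurement on the original $k$ copies. Hence $D(\Gamma_m(\omega)\|\Gamma_m(\sigma))\le C$ for every $m$.

As $m\to\infty$, these two states converge in trace norm to $\omega\oplus0$ and $\sigma\oplus0$. Lower semicontinuity of $D$ gives $D(\omega\|\sigma)\le C$. ∎
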